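\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,framed,enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\Ex}{\mathbf{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\Rot}{\mathsf{Rot}}
\newcommand{\Read}{\mathsf{Read}}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle #1|}
\newcommand{\ip}[1]{\langle #1\rangle}

\begin{document}
\title{Quantum Monotonicity Testing Requires $n^{1/6-o(1)}$ Queries}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Monotonicity of a function $f:\{0,1\}^n\to\{0,1\}$ can be tested at constant distance with $\Ot(n^{1/4})$ quantum queries (Belovs and Blais, 2015). We prove that $n^{1/6-o(1)}$ quantum queries are necessary. The proof goes through an $\Omega(d^{1/3-o(1)})$ bound for testing the Lipschitz property of three-valued functions on the $d$-dimensional hypercube.
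\end{abstract}

\section{Introduction}

A function $f:\{0,1\}^n\to\{0,1\}$ is monotone if changing an input bit from $0$ to $1$ never decreases its value. It is $\eps$-far from monotone if it disagrees with every monotone function on more than $\eps2^n$ points. An $\eps$-tester queries $f$ and tells these two cases apart with probability $2/3$. A quantum tester may query in superposition, through the unitary $\ket{x,b}\mapsto\ket{x,b\oplus f(x)}$. All testers in this paper may be adaptive and have two-sided error.

For constant $\eps$, the classical exponent is known. The $O(n)$-query edge tester~\cite{GGLRS,DGLRRS} was improved in~\cite{CS16,CST}, and Khot, Minzer and Safra~\cite{KMS} reached $\Ot(\sqrt n)$ with a non-adaptive tester. Chakrabarty and Seshadhri~\cite{CS19} showed that adaptivity brings the cost down to roughly the total influence of $f$, and asked whether adaptivity always helps. Following adaptive lower bounds of $\widetilde\Omega(n^{1/4})$ by Belovs and Blais~\cite{BB16} and $\widetilde\Omega(n^{1/3})$ by Chen, Waingarten and Xie~\cite{CWX}, a recent theorem of Chen, Chen, Cui, Pires and Stockwell~\cite{CCCPS} gives $\Omega(n^{1/2-\delta})$ for every $\delta>0$, at a constant distance depending on $\delta$. So classical adaptivity does not change the exponent.

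Much less is known about quantum testers. Belovs and Blais~\cite{BB15} gave one with $\Ot(n^{1/4}/\sqrt\eps)$ queries. Caro, Naik and Slote~\cite{CNS} studied the weaker model in which the tester only receives copies of $\sum_x\ket{x,f(x)}$, and Naik~\cite{Naik} proved tight bounds there. Naik's table of the known results lists no lower bound for quantum queries. The classical proofs do not carry over. For example, the hard functions of~\cite{CCCPS} hide one variable of constant influence, and Fourier sampling exposes it.

Quantum queries give exponential savings for some testing problems~\cite{MdW}. How much can they save for monotonicity?

\subsection{Results}

We show that the saving is essentially at most cubic.

\begin{theorem}\label{thm:intro}
There is an absolute constant $\eps_0>0$ such that every quantum $\eps_0$-tester for monotonicity of functions $\{0,1\}^n\to\{0,1\}$ makes at least $n^{1/6}\cdot2^{-O(\sqrt{\log n})}$ queries.
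\end{theorem}

Call an edge $zz'$ of the hypercube \emph{bad} for $F:\{\pm1\}^d\to\{-1,0,1\}$ if $F(z)F(z')=-1$. The function is Lipschitz~\cite{JR} exactly when it has no bad edge. Most of the work goes into the following bound.

\begin{theorem}\label{thm:lip}
There is an absolute constant $\eps_1>0$ such that every quantum $\eps_1$-tester for the Lipschitz property of functions $\{\pm1\}^d\to\{-1,0,1\}$ makes at least $d^{1/3}\cdot2^{-O(\sqrt{\log d})}$ queries.
\end{theorem}

Theorem~\ref{thm:intro} does not match the upper bound of~\cite{BB15}. It places the quantum exponent between $1/6$ and $1/4$, and we do not know its value.

\section{Preliminaries}

We write $c,C$ for positive absolute constants that may change from line to line. The parameter $m$ is large. From now on $\Ot(\cdot)$ hides powers of $\log m$, and $\poly$ means $m^{O(1)}$. The point $y^s$ is $y$ with coordinate $s$ flipped, and $B(y,r)$ is a Hamming ball. Set
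\[
\theta=\log m,\qquad t=\theta^{-4},\qquad \eta=\Pr[g\ge\theta]=m^{-\omega(1)},
\]
where $g$ is a standard Gaussian. Then $\Pr[g\ge\theta-1/\theta]\le C\eta$ and $\Pr[\theta+2/\theta\le g\le\theta+3/\theta]\ge c\eta$.

Let $\fh=(\mathbb R^2)^{\otimes m}$. For $y\in\{\pm1\}^m$ put
\[
v_y=\bigotimes_{i=1}^m\big(\sqrt{1-t}\,\ket0+y_i\sqrt t\,\ket1\big),\qquad\text{so that}\qquad \ip{v_y,v_{y'}}=(1-2t)^{\dist(y,y')}.
\]
Let $n^y_i$ be the projection that removes the $i$th factor of $v_y$ from the $i$th copy of $\mathbb R^2$, and let $N_y=\sum_in_i^y$. A \emph{pair of fields} is $G(y)=\ip{\zeta,v_y}$ and $H(y)=\ip{\zeta',v_y}$, where $\zeta,\zeta'$ are independent standard Gaussian vectors in $\fh$.

We use the standard description of $L^2(\zeta,\zeta')$ as a Fock space~\cite{Janson}. A homogeneous Hermite polynomial of degree $N$ is a symmetric tensor of $N$ \emph{particles}. Each particle has a state in $\fh$ and is either a $G$-particle or an $H$-particle. The constants form the \emph{vacuum}. For operators $M$ on one particle and $M'$ on two,
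\begin{equation}\label{eq:fock}
\Big\langle\xi,\sum_hM^{(h)}\xi\Big\rangle=\Ex\ip{\nabla\xi,M\nabla\xi},\qquad
\Big\langle\xi,\sum_{h\ne h'}M'^{(hh')}\xi\Big\rangle=\Ex\ip{\nabla^2\xi,M'\nabla^2\xi},
\end{equation}
where $h,h'$ run over particles. The function $\xi$ may be vector-valued. Let $\Pi_y$ project on the states having at least one $G$-particle in state $v_y$. Then $I-\Pi_y$ averages over $G(y)$ while fixing all independent directions. Hence
\begin{equation}\label{eq:floor}
\big\|\one[G(y)\ge\theta-1/\theta]\,(I-\Pi_y)\big\|\le C\sqrt\eta .
\end{equation}

For an operator $X\succeq I$ define the capped logarithm $\lg X=\log\frac{1+e^{-m}}{X^{-1}+e^{-m}}$. As a scalar function it satisfies $\lg1=0$ and $\min(\log x,m)-1\le\lg x\le\min(\log x,m+1)$. The next lemma lets us ignore polynomial factors in exponential weights.

\begin{lemma}\label{lem:log}
Let $X,Y\succeq I$, $\|T\|\le C$ and $\|X^{1/2}TY^{-1/2}\|\le\poly$.
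\begin{enumerate}[noitemsep,label=(\alph*)]
\item For $p\in\{1,2\}$, $\|(\lg X)^pT\xi\|\le\Ot(1)\|(1+\lg Y)^p\xi\|$.
\item If $X=Y$ and $T=T^\dagger$, then $\|[(\lg X)^2,T]\xi\|\le\Ot(1)\|(1+\lg X)\xi\|$.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $T(Y^{-1}+e^{-m})T^\dagger\preceq\poly\cdot(X^{-1}+e^{-m})$. So the block $T_{ij}$ of $T$ from the spectral band $\lg Y\in[j,j+1)$ to the band $\lg X\in[i,i+1)$ has norm at most $\poly\cdot e^{-(i-j)/2}$. The blocks with $i>j+C\log m$ have total norm at most $m^{-10}$ and can be discarded.

For (a), split $\xi$ into $O(\log m)$ parts according to the dyadic range of $1+\lg Y$. On each part, what remains of $T$ produces a vector with $\lg X\le C(1+\lg Y+\log m)$. For (b), symmetry leaves only the $O(\log m)$ diagonals $|i-j|\le C\log m$. On these, the $(i,j)$ block of the commutator has norm $\Ot(1+j)$.
\end{proof}

\paragraph{Idea.} A Talagrand DNF turns a Lipschitz testing problem in dimension $d$ into a monotonicity testing problem in dimension $d^2$. We therefore want to hide bad edges.

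Start in dimension $m$ with many sparse, well separated \emph{cells}, each being a region where a hidden Gaussian field is high. In a no-instance the sign of $F$ on a cell flips across one secret coordinate. An algorithm that has spent $p$ queries in a cell can move about $p^2$ coordinates without leaving it. Its next query then detects the secret with amplitude about $p/\sqrt m$. This gives hardness $m^{1/4}$.

We then slow the algorithm down. Erase all but a random $O(1/K)$ fraction of the points, keeping the two ends of a bad edge together. Each effective query now costs $\sqrt K$ real ones. To restore the density, combine $K$ independent copies on disjoint variables. One round with a large $K$ fails, because a single query can try an edge in each of the $K$ copies. We use $L$ rounds with a small $K$ instead. When $K^L=\sqrt m$, the hardness is nearly $\sqrt m$ and the dimension is $m^{3/2}$.

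Several tools are borrowed. Selecting a subfunction by a uniquely satisfied term of a random DNF~\cite{Tal} is the device of~\cite{BB16,CWX,CCCPS}. Making a bounded function monotone by adding the Hamming weight appears in~\cite{BBM}. The erasures are simulated with Zhandry's compressed oracles~\cite{Zha}, in the form for non-uniform product distributions~\cite{HM}. The final comparison follows the pattern of the adversary method with negative weights~\cite{HLS}.

\section{Reduction}

\begin{lemma}\label{lem:red}
Let $d$ be even and large. There is a randomized map from functions $F:\{\pm1\}^d\to\{-1,0,1\}$ to functions $f:\{0,1\}^{d^2}\to\{0,1\}$ such that a quantum query to $f$ takes two queries to $F$, and the following hold. If $F$ is Lipschitz, then $f$ is monotone. If $F$ has a matching of bad edges covering $\gamma2^d$ points, then $f$ has a matching of violated edges of expected size at least $c\gamma2^{d^2}$.
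\end{lemma}
\begin{proof}
Pick $a\in\{\pm1\}^d$ uniformly. For $u\in\{0,1\}^d$ let $a\circ u$ have coordinates $a_i(-1)^{u_i}$, and let
\[
g(u)=\one\big[\,|u|+F(a\circ u)>d/2\,\big].
\]
If $F$ is Lipschitz then $g$ is monotone.

Split $x\in\{0,1\}^{d^2}$ into $d$ blocks of $d$ bits. A block is \emph{low} if its weight is below $d/2$, \emph{critical} if its weight is $d/2$ or $d/2+1$, and \emph{high} otherwise. Let $\ell=\lceil\sqrt d\rceil$. Pick $2^\ell$ terms, each a tuple of $\ell$ independent uniform block indices. A term is \emph{live} if none of its blocks is low. Set $f(x)=0$ if no term is live and $f(x)=1$ if at least two are. If exactly one term is live, count its critical positions. Set $f(x)=0$ if there are at least two, $f(x)=1$ if there is none, and $f(x)=g(u)$ if there is exactly one and it holds the block $u$.

As $x$ increases, the set of live terms grows and the set of critical positions of a live term shrinks. So $f$ is monotone whenever $g$ is. Evaluating $f$ takes one value of $F$, which we compute and then uncompute.

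For uniform $x$, with constant probability the fraction $\nu$ of blocks that are not low is $1/2\pm O(1/\sqrt d)$, and the fraction $\sigma$ of critical blocks is $\Theta(1/\sqrt d)$. In that case the last clause of the definition applies with probability
\[
2^\ell\cdot\ell\sigma(\nu-\sigma)^{\ell-1}(1-\nu^\ell)^{2^\ell-1}=\Theta(1).
\]
Condition on the terms and on which blocks are low, critical and high. The selected block $u$ has weight $d/2$ with probability at least $1/2$, and $a\circ u$ is uniform and independent of $u$. So with probability at least $\gamma/8$ we have $|u|=d/2$, the point $a\circ u$ is the $+1$ end of a matched edge in some direction $i$, and $u_i=0$. Raising $u_i$ then gives a violated edge of $f$. These edges are disjoint.
\end{proof}

\section{Hard functions}

Let $K$ be a power of two exceeding a large constant, let $L\ge1$, and put $m=K^{2L}$ and $d=mK^L=K^{3L}$. Take a complete $K$-ary tree of height $L$. Each leaf has its own $m$ coordinates, and each node has the coordinates of the leaves below it. We use the same letter for a point and for its restriction to a node. Fix a smooth nondecreasing function $\chi$ with $\chi=0$ on $(-\infty,0]$ and $\chi=1$ on $[1,\infty)$. Figure~\ref{fig:hard} defines a random function $F$ for each $\mu\in[0,1]$. All choices in it are independent, conditioned on the earlier ones.

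\begin{figure}[ht]
\begin{framed}
\noindent\textbf{Parameter:} $\mu\in[0,1]$.
\begin{enumerate}[itemsep=2pt]
\item Each leaf has $\lceil1/\eta\rceil$ \emph{cells}. A cell $\alpha$ has a pair of fields $G,H$ and a \emph{type} $\tau$. The type is $0$ with probability $1-\mu$, and otherwise a uniform coordinate of the leaf. We use the convention $y_0=1$.
\item For each cell and each point $y$ of its leaf define the angles
\begin{gather*}
a=\tfrac\pi2\,\chi\big(\theta(G(y)-\theta)+1\big),\qquad
b=\tfrac\pi2\prod_{y'\in B(y,2)}\chi\big(\theta(G(y')-\theta)\big),\\
c_\pm=a\prod_{y'\in B(y,1)}\chi\big(\pm\theta\,y_\tau H(y')\big).
\end{gather*}
The \emph{status} of the cell at $y$ is \emph{out}, \emph{shell} or \emph{core}, with probabilities $\cos^2a$, $\sin^2a\cos^2b$ and $\sin^2a\sin^2b$. Its \emph{value} at $y$ is $\pm1$ with probability $\sin^2c_\pm$, and $0$ otherwise.
\item The cell $\alpha$ \emph{owns} $y$ if it is core at $y$ and all other cells of the leaf are out at $y$. It is \emph{visible} at $y$ if moreover its value $e$ is nonzero. In that case the \emph{answer} of the leaf at $y$ is $(\alpha,e,\phi)$. The \emph{flag} $\phi$ is $1$ if $\tau\ne0$ and $\alpha$ is visible at $y^\tau$, and is $0$ otherwise. If no cell is visible, the answer is $\bot$.
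\item The \emph{record} of an answer $(\alpha,e,\phi)$ at a point $z$ of a node is $(\alpha,\{(z,e)\})$ if $\phi=0$, and $(\alpha,\{(z,e),(z^\tau,-e)\})$ if $\phi=1$. Each non-root node $v$ keeps each of its records with probability $\rho_v$. The \emph{masked answer} equals the answer if its record is kept, and is $\bot$ otherwise.
\item If exactly one child of an internal node has a masked answer other than $\bot$ at $z$, that is the node's answer. Otherwise its answer is $\bot$.
\item $F(z)=e$ if the root answers $(\alpha,e,\phi)$ at $z$, and $F(z)=0$ if it answers $\bot$.
\end{enumerate}
\end{framed}
\caption{\textbf{The random function $F$.} The number $\rho_v$ is chosen so that a masked answer differs from $\bot$ with probability exactly $1/K$.}
\label{fig:hard}
\end{figure}

\begin{lemma}\label{lem:yesno}
The numbers $\rho_v$ are well defined, do not depend on $\mu$, and are at most $C/K$. If $\mu=0$, then $F$ is always Lipschitz. If $\mu=1$, then $F$ has a matching of bad edges of expected size at least $c2^d$.
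\end{lemma}
\begin{proof}
Fix a leaf, a point $y$, a cell $\alpha$ and a coordinate $s$. With probability at least $c\eta$ we have $G(y)\in[\theta+2/\theta,\theta+3/\theta]$ and $|H(y)|\ge1$. Conditioned on such values of $G(y)$ and $H(y)$, with probability $1-o(1)$ we have $G\ge\theta+1/\theta$ throughout $B(y,3)$, and $H$ has one sign and absolute value at least $1/\theta$ there. Indeed, there are $O(m^3)$ points to check, and each conditional standard deviation is $O(\theta^{-2})$. With probability at least $(1-C\eta)^{\lceil1/\eta\rceil}\ge c$, all other cells have $G\le\theta-1/\theta$ at both $y$ and $y^s$. Then $\alpha$ is visible at both points.

Sum over $\alpha$. The leaf's answer differs from $\bot$ with probability at least $c$, and when $\mu=1$ it is flagged with probability at least $c$. The first probability does not depend on $y$ or on the types, since $H$ is symmetric. At an internal node it equals $(1-1/K)^{K-1}\ge1/3$. This proves the claims about $\rho_v$. The conditional probability of a flag is the same at all heights.

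If $\alpha$ owns $y$, then $G>\theta$ on $B(y,2)$, so $\alpha$ is not out anywhere on this ball. Therefore
\begin{equation}\label{eq:sep}
\text{points owned by different cells of a leaf are at distance at least $3$.}
\end{equation}
A nonzero value at $y$ equals $y_\tau\,\mathrm{sign}\,H(y)$, and it forces $H$ to have one sign on $B(y,1)$.

Let $\mu=0$. By the last two facts, adjacent points of a leaf with answers other than $\bot$ have the same value. Masking preserves this property. So does Step 5, since adjacent points differ in only one child and hence must select the same child.

Let $\mu=1$. If a node answers $(\alpha,e,1)$ at $z$, then it answers $(\alpha,-e,1)$ at $z^\tau$. This holds at a leaf. It passes upward because the two answers have the same record and the siblings see the same point. So the flagged answers of the root form a matching of bad edges.
\end{proof}

\noindent Theorems~\ref{thm:intro} and~\ref{thm:lip} will follow from the next statement.

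\begin{theorem}\label{thm:main}
Let $P(\mu)$ be the acceptance probability on $F$ of a quantum algorithm with $q\le K^L$ queries. Then $|P(1)-P(0)|\le q\cdot C^L\cdot\Ot\big(\sqrt{K/m}\big)$.
\end{theorem}

\section{Simulation}\label{sec:sim}

We keep all the randomness of $F$ in hidden quantum registers.

Each cell has the space $L^2(\zeta,\zeta')$, initially in the vacuum. It has a type register, initially $\sqrt{1-\mu}\ket0+\sqrt{\mu/m}\sum_s\ket s$. For each point $y$ it has a status register and a value register, initially $\ket{\mathrm{out}}$ and $\ket0$. Let $V(y)$ be the product of plane rotations, by the angles $a,b,c_\pm$, that takes these two states to the square roots of the distributions in Step 2. It is a function of the fields with first and second derivatives bounded by $\poly$. It is the identity when $G(y)\le\theta-1/\theta$, and its status part depends on $G$ only.

A \emph{decoded} operator is one that is diagonal in the fields, types, statuses and values after all the $V(y)$ have been applied. Decoded projections commute with each other.

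Each non-root node has a \emph{table}, with one qubit for each possible record. We identify a basis state of the table with a set of records, initially empty.

Fix the query point $z$; everything below is controlled on it. Answers are passed in workspace arrays that have one \emph{slot} per cell, initially blank. To \emph{write} $(\alpha,e,\phi)$ is to swap this answer with the blank state in slot $\alpha$. We define the following operators.
\begin{itemize}[itemsep=2pt]
\item At a leaf $v$, $U_v$ is the decoded operator that writes the answer of the leaf, if it is not $\bot$.
\item $\Rot_v$ acts when exactly one slot is filled. It applies the rotation with $\ket0\mapsto\sqrt{1-\rho_v}\ket0+\sqrt{\rho_v}\ket1$ to the qubit of that answer's record, provided the table holds fewer than $m$ other records. Thus $\|\Rot_v-I\|\le C/\sqrt K$.
\item $R_v=U_v\Rot_vU_v$. This uses a fresh array, which it returns blank.
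\item $\Read_v$ acts when exactly one record in the table contains $z$. It writes the answer that this record encodes at $z$.
\item $O_v=R_v^\dagger\Read_vR_v$. Also $Q_v=R_v^\dagger\,\one[\text{exactly one record contains }z]\,R_v$.
\item At an internal node $v$, with $u$ and $u'$ running over its children,
\begin{equation}\label{eq:unique}
U_v=I+\sum_u(O_u-I)\prod_{u'\ne u}(I-Q_{u'}).
\end{equation}
\end{itemize}
The operators $U_v$ and $O_v$ are unitary involutions. We have $O_v-I=Q_v(O_v-I)Q_v$ and $Q_v=I-\bra{\text{blank}}O_v\ket{\text{blank}}$. A query to $F$ is simulated by applying $U_{\rm root}$, copying the value out, and applying $U_{\rm root}$ again.

\begin{lemma}\label{lem:sim}
In this simulation the algorithm accepts with probability $P(\mu)$.
\end{lemma}
\begin{proof}
Let $\mathcal V$ be the following unitary. It first applies all the $V(y)$. Then it visits the nodes from the bottom up and rotates the qubit of every record that arises from an answer of the node. These answers are read off the registers below. After $\mathcal V$, the initial state is a purification of the random choices in Figure~\ref{fig:hard}. In that picture the masked answer of $v$ is given by $\Read_v$.

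Only one rotated record of $v$ can contain $z$, namely the record of the answer at $z$. The rotations at higher nodes commute with $\Read_v$. So, by induction on the height, conjugating $\Read_v$ by $\mathcal V$ gives $R_v^\dagger\Read_vR_v$ on all states that occur. Finally, one query changes a table by at most $4^{L+1}$ records, so the cap of $m$ is never reached.
\end{proof}

An \emph{item} is a record in a table or an answer in a slot. Its \emph{points} are the one or two points of its record, restricted to the leaf of its cell.

\begin{definition}
The \emph{admissible} subspace $\cH$ consists of the states in which
\begin{itemize}[noitemsep]
\item every decoded status has positive probability given the fields;
\item every point of every item is owned, in the decoded sense, by the item's cell;
\item flagged items belong to cells of nonzero type $\tau$, and their points differ in coordinate $\tau$;
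\item every table holds at most $m$ records.
\end{itemize}
\end{definition}

The initial state is admissible and all the operators above preserve $\cH$. In an admissible state, \eqref{eq:sep} holds for the points of items, and $G(y)\ge\theta$ at each point $y$ of an item of the cell.

\section{Age}

We now define an operator that measures how far the algorithm has travelled in a cell. On $\fh\otimes\fh$, let $S_i$ project on the antisymmetric vector of the two $i$th factors. Put $D=\sum_iS_i$ and
\[
w(j)=\Big(\sum_{\ell\ge2}e^{-\ell}(1-1/\ell)^j\Big)^{-1},\qquad W(k)=\Ex\,w\big(\mathrm{Bin}(k,1/2)\big).
\]
Then $w(j)\le w(j+1)\le2w(j)$ and $e^{\sqrt j}\le w(j)\le Ce^{C\sqrt j}$. For the lower bound use $\ell/2+j/\ell\ge\sqrt{2j}$. For the upper bound keep only the term $\ell=\lceil\sqrt j\rceil+2$. It follows that $ce^{c\sqrt k}\le W(k)\le Ce^{C\sqrt k}$. We abbreviate $w(D)$ to $w$, and write $\|x\|_w=\|w^{1/2}x\|$.

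\begin{definition}
Let $N$ be the number of particles of a cell and $\Omega=I+N+\sum_{h\ne h'}w^{(hh')}$. The \emph{age} of the cell is $A=\lg\Omega$. For a node $v$, let $\cN_v=\sum_\alpha A_\alpha^2$, summed over the cells below $v$.
\end{definition}

The age is $0$ on the vacuum and lies between $1/2$ and $m+1$ on its orthogonal complement.

\begin{lemma}\label{lem:token}
For all points $y,y'$ the following hold.
\begin{enumerate}[noitemsep,label=(\alph*)]
\item $\|\Omega^{1/2}\Pi_y\Omega^{-1/2}\|\le C$.
\item $\Pi_y\sum_hW(N_y)^{(h)}\preceq C\,\Omega$.
\item $\Pi_{y'}\Pi_y\Pi_{y'}\preceq Ce^{-c\sqrt{t\cdot\dist(y,y')}}\,\Omega$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $p=\ket{v_y}\bra{v_y}$. The projection $S_i$ is unchanged when both factors undergo the same rotation, so we may compute as if $v_y=\ket{0\cdots0}$. On one pair of factors, with $p_i=\ket0\bra0\otimes I$,
\[
p_i(I-S_i/\ell)p_i=\ket{00}\bra{00}+\big(1-\tfrac1{2\ell}\big)\ket{01}\bra{01}\preceq I-S_i/(\ell+1).
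\]
The inequality holds because $\bra{01}(I-S_i/(\ell+1))^{-1}\ket{01}=1+\frac1{2\ell}$. Take the tensor product over $i$ and sum over $\ell$. This gives $(p\otimes I)w^{-1}(p\otimes I)\preceq3w^{-1}$, or equivalently
\begin{equation}\label{eq:proj}
(p\otimes I)\,w\,(p\otimes I)\preceq3w .
\end{equation}
Since $p_iS_ip_i=\frac12\ket{01}\bra{01}$, the left side of~\eqref{eq:proj} equals $p\otimes W(N_y)$. From now on let $p$ act on $G$-particles only and vanish on $H$-particles; \eqref{eq:proj} remains true.

(a) Let $\Ex_y=I-\Pi_y$. Then $\nabla\Ex_y\xi=(I-p)\Ex_y\nabla\xi$ and $\nabla^2\Ex_y\xi=(I-p)^{\otimes2}\Ex_y\nabla^2\xi$. Apply~\eqref{eq:fock}, \eqref{eq:proj} and Jensen's inequality.

(b) The operators $p$ and $N_y$ commute, and $\Pi_y\preceq\sum_hp^{(h)}$. So the left side is at most
\[
\sum_{h\ne h'}p^{(h)}W(N_y)^{(h')}+W(0)N,
\]
which is at most $C\Omega$ by~\eqref{eq:proj}.

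(c) In the state $v_y$, the observable $N_{y'}$ is binomial with parameters $\dist(y,y')$ and $4t(1-t)$. Hence $\delta:=\ip{v_y,W(N_{y'})^{-1}v_y}\le Ce^{-c\sqrt{t\cdot\dist(y,y')}}$. By Cauchy--Schwarz, $p\preceq\delta W(N_{y'})$. Sum this over the particles and apply (b) at $y'$.
\end{proof}

\begin{lemma}\label{lem:cell}
Let $O$ be the decoded operator that writes the status and value of one cell at $y$, unless the status is out. Then $\|[A^2,O]\xi\|\le\Ot(1)\big(\|A\xi\|+\sqrt\eta\,\|\xi\|\big)$ for all $\xi$.
\end{lemma}
\begin{proof}
Write $O=O_0+T$, where $O_0$ is the same operator without the conjugation by $V(y)$. Then $O_0$ commutes with $A$. The operator $T$ is multiplication by a Hermitian matrix that depends only on the fields in $B(y,2)$. It has norm at most $2$, has two derivatives bounded by $\poly$, and vanishes when $G(y)\le\theta-1/\theta$.

Suppose first that $\xi$ is in the vacuum. Then $\|T\xi\|\le C\sqrt\eta\|\xi\|$, and $\|\Omega^{1/2}T\xi\|\le\poly\cdot\sqrt\eta\|\xi\|$ by~\eqref{eq:fock}. Lemma~\ref{lem:log}(a), with $Y=I$, gives $\|A^2T\xi\|\le\Ot(\sqrt\eta)\|\xi\|$.

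Now let $\xi$ be orthogonal to the vacuum, so that $\|\xi\|\le2\|A\xi\|$. By~\eqref{eq:floor}, $T$ is within $C\sqrt\eta$ of $T'=\Pi_yT\Pi_y$. Since $m^2\sqrt\eta\le1$, we may replace $T$ by $T'$. By Lemma~\ref{lem:log}(b) it then suffices to show $\|\Omega^{1/2}T'\Omega^{-1/2}\|\le\poly$. By Lemma~\ref{lem:token}(a), it is enough to prove $\|\Omega^{1/2}T\varphi\|\le\poly\cdot\|\Omega^{1/2}\varphi\|$ when $\varphi=\Pi_y\varphi$.

Expand $\nabla(T\varphi)$ and $\nabla^2(T\varphi)$ by the product rule. The derivatives of $T$ lie in the directions $v_{y'}$ with $y'\in B(y,2)$. Each such $v_{y'}$ is obtained from $v_y$ by unitaries on at most two factors, and these change $D$ by at most $2$. So $\|v_{y'}\otimes x\|_w\le C\|v_y\otimes x\|_w$ for every $x$. All terms are now directly bounded by $\poly\cdot\ip{\varphi,\Omega\varphi}$, except for the mixed ones. These contribute at most
\[
\poly\cdot\Ex\|v_y\otimes\nabla\varphi\|_w^2=\poly\cdot\Big\langle\varphi,\sum_hW(N_y)^{(h)}\varphi\Big\rangle ,
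\]
and Lemma~\ref{lem:token}(b) bounds this too.
\end{proof}

\section{Planting a secret}

For each cell $\alpha$ we build an operator $\Gamma_\alpha$ that changes its type from $0$ to a uniform coordinate and nearly commutes with queries. It has three ingredients. Fix a coordinate $s$ of the leaf of $\alpha$.

\paragraph{The sign.} Let $X_s$ act on the $s$th factor of $\fh$ by the matrix with off-diagonal entries $\sqrt{(1-t)/t}$ and $\sqrt{t/(1-t)}$, chosen so that $X_sv_y=y_sv_y$ for all $y$. Let $J_s$ be the identity when the number of $H$-particles is even. When that number is odd, let $J_s$ be the average of $X_s^{(h)}$ over the $H$-particles. Then $\|J_s\|\le t^{-1/2}$.

\paragraph{The weights.} Consider one table, and number the leaves below its node from left to right. The \emph{stem} of a record is the number $\ell$ of its cell's leaf, together with the restriction of the record to leaves $1,\dots,\ell-1$. The two points of a flagged record give the same stem. Let $M_\ell(z)$ count the records whose leaf number is at least $\ell$ and which agree with $z$ on leaves $1,\dots,\ell-1$. This count depends only on the stems and is nonincreasing in $\ell$. Since the table has at most $m$ records,
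\begin{equation}\label{eq:harm}
\sum_{\ell:\,M_\ell(z)>0}\Big(1-\frac{M_{\ell+1}(z)}{M_\ell(z)}\Big)\le1+\log m .
\end{equation}
For an unflagged record $r$ of $\alpha$ at the point $z'$, with leaf number $\ell$, put
\[
x(r,s)=1-\frac{M_{\ell+1}(z'^{\,s})}{M_\ell(z')}\in[0,1].
\]
Let $k_s$ be the following diagonal operator. It is $0$ unless the points of all items of $\alpha$ agree in coordinate $s$. If they do, it is the product of $x(r,s)$ over the records $r$ of $\alpha$ in all tables. These weights will stop one query from testing many stored neighbours at once.

\paragraph{The flags.} Let $\iota_s$ act on all items of $\alpha$. It replaces an item with point $y$ by its flagged version, controlled on the decoded event that $\alpha$, taken with type $s$, is visible at $y^s$. It is an isometry on states whose items all have a given value in coordinate $s$. There are two such values, so $\|\iota_sk_s\|\le\sqrt2$.

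\begin{definition}
$\Gamma_\alpha=m^{-1/2}\sum_s\ket s\bra0\otimes\iota_sk_sJ_s$, where $\ket s\bra0$ acts on the type of $\alpha$. For a node $v$, $\Gamma_v=\sum_\alpha\Gamma_\alpha$, summed over the cells below $v$.
\end{definition}

Both $\Gamma_\alpha$ and $\Gamma_\alpha^\dagger$ preserve $\cH$. They preserve all stems, and they preserve which slots are blank. They see the items of other cells only through stems. So if $u,u'$ are siblings, then $\Gamma_u$ and $\Gamma_u^\dagger$ commute with $\Gamma_{u'}$, $\Gamma_{u'}^\dagger$, $O_{u'}$ and $Q_{u'}$.

\begin{lemma}\label{lem:table}
On $\cH$, the commutators of $\Gamma_v$ with $\Rot_v$, $\Rot_v^\dagger$ and $\Read_v$ have norm $\Ot(m^{-1/2})$.
\end{lemma}
\begin{proof}
\emph{Rotations.} Delete from $k_s$ the factors $x(r,s)$ that come from the table of $v$. The resulting version of $\Gamma_\alpha$ commutes with $\Rot_v$. This is clear when the filled slot belongs to another cell. If it belongs to $\alpha$, the slot is itself an item. So the rotated record does not affect agreement, and $\iota_s$ gives the record and the slot the same flag.

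It remains to see how the deleted factors change when a record $r'$ at $z$, with leaf number $\ell'$, is added to the table. The new factor satisfies $\sum_s(1-x(r',s))\le1$. An old record $r$ with leaf number $\ell$ is affected only if $\ell\le\ell'$ and $r$ agrees with $z$ on the earlier leaves. In that case the denominator in $x(r,s)$ increases by one. The numerators, whose sum over $s$ is at most $M_\ell(z)$, increase by at most one in total. So the changes of $x(r,s)$ sum over $s$ to at most $2/M_\ell(z)$. There are at most $M_\ell(z)-M_{\ell+1}(z)$ affected records with leaf number $\ell$.

Let $c_\alpha$ be the sum of these bounds over the records of $\alpha$. By~\eqref{eq:harm}, $\sum_\alpha c_\alpha=O(\log m)$. The numbers $c_\alpha$ are determined by the cells and stems of $r'$ and of the other records, and every operator involved preserves these data. With the data fixed, $\|[\Gamma_\alpha,\Rot_v]\|\le Cc_\alpha/\sqrt{tm}$. Sum over $\alpha$. The same argument applies to $\Rot_v^\dagger$.

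\emph{Reading.} The $s$th summand of $\Gamma_\alpha$ commutes with $\Read_v$ unless the table holds a record $r$ of $\alpha$ at $z^s$. Indeed, otherwise the same records contain $z$ before and after, and copying a record to a slot does not affect agreement.

Let $\ell$ be the leaf number of $\alpha$. Define the diagonal operator $\gamma_\alpha$ to be $1-M_{\ell+1}(z)/M_\ell(z)$ if some record of $\alpha$ in this table contains a point $z^s$ with $s$ in that leaf, and $0$ otherwise. In the exceptional case, $k_s\le x(r,s)=\gamma_\alpha$. For a given table at most one exceptional $s$ has $k_s\ne0$, since records at $z^s$ and $z^{s'}$ disagree in both coordinates. Moreover, $\gamma_\alpha$ has the same value on the input and on the output of the commutator. Hence $[\Gamma_\alpha,\Read_v]=\gamma_\alpha^{1/2}T_\alpha\gamma_\alpha^{1/2}$ with $\|T_\alpha\|\le C/\sqrt{tm}$.

By~\eqref{eq:sep}, at most one cell per leaf has $\gamma_\alpha\ne0$. So $\sum_\alpha\gamma_\alpha\le1+\log m$ by~\eqref{eq:harm}, and Cauchy--Schwarz finishes the proof.
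\end{proof}

\begin{lemma}\label{lem:leaf}
If $v$ is a leaf and $\xi\in\cH$, then $\|[\Gamma_v,U_v]\xi\|$ and $\|[\Gamma_v^\dagger,U_v]\xi\|$ are at most $\Ot(m^{-1/2})\|(\cN_v+1)^{1/2}\xi\|$.
\end{lemma}
\begin{proof}
Let $y$ be the query point in this leaf, and let $P_\alpha$ be the decoded projection on the event that $\alpha$ owns $y$. These projections are mutually orthogonal and do not involve any $H$ field. So they commute with $U_v$ and with every $\Gamma_\beta$. Off the range of $P_\alpha$, the operator $U_v$ involves neither the $H$ field, the type nor the slot of $\alpha$, and it commutes with $\Gamma_\alpha$. We can therefore fix $\alpha$ and work on the range of $P_\alpha$.

Let $\Delta$ be the largest distance from $y$ to a point of an item of $\alpha$, with $\Delta=0$ if there is no item. Put
\[
Z=I+\sum_{H\text{-particles }h}W(N_y)^{(h)},\qquad Y=Z+e^{C_1\sqrt\Delta},\qquad\fr=1+\lg Y,
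\]
where $C_1$ is a large constant. We prove two bounds. For $\varphi\in\cH$ in the range of $P_\alpha$, and for $\xi\in\cH$,
\begin{align}
\|[\Gamma_\alpha,U_v]\varphi\|+\|[\Gamma_\alpha,U_v]^\dagger\varphi\|&\le\Ot(m^{-1/2})\|\fr\varphi\|,\label{eq:one}\\
\|\fr P_\alpha\xi\|&\le\Ot(1)\big(\|P_\alpha\xi\|+\|A_\alpha\xi\|\big).\label{eq:two}
\end{align}
Squaring and summing over $\alpha$ then proves the lemma.

\emph{Proof of~\eqref{eq:one}.} Let $U^{(s)}$ write the answer of $\alpha$, taken with type $s$, but always with flag $0$. For type $s$ we have $U_v\iota_s=\iota_sU^{(s)}$. Let $J_s^y$ be $1$ on an even number of $H$-particles and $y_s$ on an odd number. It implements the substitution $H\mapsto y_sH$, so $U^{(s)}J_s^y=J_s^yU^{(0)}$.

Write $k_s=k_s'a_s$, where $k_s'$ is computed without the slot being written. Let $\mathcal D$ be the set of coordinates in which $y$ differs from the point of the first other item of $\alpha$, in a fixed order; it is empty if there is no such item. We may take $a_s=0$ if the slot is filled and $s\in\mathcal D$, and $a_s=1$ otherwise. Note that $|\mathcal D|\le\Delta$. Let $B$, $U'$ and $a$ act on type $s$ as $\iota_sk_s'$, $U^{(s)}$ and $a_s$. Then $\|B\|\le\sqrt2$. Define
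\[
J=m^{-1/2}\sum_s\ket s\bra0\otimes J_s,\qquad E=m^{-1/2}\sum_s\ket s\bra0\otimes(J_s-J_s^y).
\]
The two intertwining relations above give
\begin{equation}\label{eq:split}
U_v\Gamma_\alpha-\Gamma_\alpha U_v=B\big([U',a]J+aU'E-aEU^{(0)}\big).
\end{equation}
Only the types $s\in\mathcal D$ contribute to $[U',a]J$. So for fixed $\mathcal D$ this operator has norm at most $2\sqrt{\Delta/(tm)}$.

Next, $X_s-y_s=(X_s-y_s)n_s^y$, and this operator has norm at most $2t^{-1/2}$. Let $N^*$ be the largest value of $N_y$ among the $H$-particles, or $0$ if there is none. By convexity, $\|E\varphi\|^2\le\frac4{tm}\ip{\varphi,N^*\varphi}$. Since $E$ lowers $N^*$ by $0$ or $1$, also $\|E^\dagger\varphi\|^2\le\frac C{tm}\ip{\varphi,(1+N^*)\varphi}$. Both $\sqrt\Delta$ and $\sqrt{1+N^*}$ are at most $C\fr$.

To bound~\eqref{eq:split} and its adjoint, it remains to show that $\|\fr\Phi\varphi\|\le\Ot(1)\|\fr\varphi\|$ for $\Phi\in\{U^{(0)},U',B^\dagger\}$. Each such $\Phi$ is bounded and changes $\Delta$ by at most one. It is multiplication by a matrix-valued function of $H$. This function depends on $H$ at $\poly$ many points within distance $\Delta+2$ of $y$, with derivatives bounded by $\poly$. At each such point $y'$ we have $\ip{v_{y'},W(N_y)v_{y'}}\le Ce^{C\sqrt\Delta}$. The product rule and~\eqref{eq:fock} give $\|Y^{1/2}\Phi\varphi\|\le\poly\cdot\|Y^{1/2}\varphi\|$. Now apply Lemma~\ref{lem:log}(a).

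\emph{Proof of~\eqref{eq:two}.} We have $\fr\le C(1+\lg Z+\sqrt\Delta)$. On $\cH$ we have $P_\alpha\preceq\one[G(y)\ge\theta]$. The operator $\lg Z$ preserves $\cH$, commutes with $P_\alpha$ and $\Pi_y$, and vanishes on the vacuum. Let $\xi'$ be the part of $\xi$ orthogonal to the vacuum. By~\eqref{eq:floor}, Lemma~\ref{lem:token}(b) and Lemma~\ref{lem:log}(a),
\[
\|(\lg Z)P_\alpha\xi\|\le\|(\lg Z)\Pi_y\xi'\|+Cm\sqrt\eta\,\|\xi'\|\le\Ot(1)\|A_\alpha\xi\|.
\]
For $\sqrt\Delta$, split $\xi$ according to the items present. Consider a part $\xi''$ with $\Delta>0$, and let $y'$ be a farthest point. This part is supported on $G(y')\ge\theta$. So $\|\xi''-\Pi_{y'}\xi''\|\le C\sqrt\eta\|\xi''\|$ by~\eqref{eq:floor}, and in particular $\|\xi''\|\le C\|A_\alpha\xi''\|$. Using~\eqref{eq:floor} again, then Lemma~\ref{lem:token}(c) and Lemma~\ref{lem:log}(a),
\[
\sqrt\Delta\,\|P_\alpha\xi''\|\le\sqrt\Delta\,\|\Pi_y\Pi_{y'}\xi''\|+C\sqrt{m\eta}\,\|\xi''\|\le\Ot(t^{-1/2})\|A_\alpha\xi''\|.\qedhere
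\]
\end{proof}

\section{Climbing the tree}

The next lemma says that errors from different children add in squares. Its constant does not depend on the number of children.

\begin{lemma}\label{lem:squares}
Let $O_u$ be unitary involutions and $Q_u$ orthogonal projections with $O_u-I=Q_u(O_u-I)Q_u$. Define $U$ by~\eqref{eq:unique}. Let $D_u$ and $w_u$ be bounded operators. For $u\ne u'$, suppose that $O_u,Q_u,D_u,D_u^\dagger,w_u$ commute with $O_{u'}$ and $Q_{u'}$, and that $D_u,D_u^\dagger$ commute with $D_{u'}$. Suppose also that the commutators of $D_u$ and $D_u^\dagger$ with $O_u$ and $Q_u$ all satisfy $\|[\cdot,\cdot]\xi\|\le\|w_u\xi\|$, for $\xi$ in a subspace preserved by every $O_u,Q_u,D_u,D_u^\dagger$. Then on that subspace
\[
\Big\|\Big[\sum_uD_u,U\Big]\xi\Big\|^2\le C\sum_u\|w_u\xi\|^2 .
\]
\end{lemma}
\begin{proof}
Call $u$ active on the range of $Q_u$, and put $X_u=O_u-I$. Let $Z_u$ project on the event that no index other than $u$ is active, and $Z_{ue}$ on the event that none other than $u,e$ is. Let $Z_u'$ project on the event that at most one index other than $u$ is active. Take either $T_u=[D_u,X_u]$ for all $u$, or $T_u=[D_u,Q_u]$ for all $u$. We claim that
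\begin{equation}\label{eq:row}
\Big\|\sum_uT_uZ_u\xi\Big\|^2\le C\sum_u\|w_uZ_u'\xi\|^2 .
\end{equation}
The vectors $Q_uT_uZ_u\xi$ are orthogonal, so they obey this bound. The remainder $r_u=(I-Q_u)T_u$ equals $(I-Q_u)D_uX_u$ or $(I-Q_u)D_uQ_u$. Since $Q_uD_u^\dagger(I-Q_u)=Q_u[Q_u,D_u^\dagger]$, both $\|r_u\varphi\|$ and $\|r_u^\dagger\varphi\|$ are at most $2\|w_u\varphi\|$. This handles the diagonal terms of $\|\sum_ur_uZ_u\xi\|^2$.

For $u\ne e$, the operators $r_u^\dagger$ and $r_e$ commute. Therefore
\[
\ip{r_uZ_u\xi,\,r_eZ_e\xi}=\ip{r_uZ_{ue}\xi,\,r_eZ_{ue}\xi}=\ip{r_e^\dagger Q_uZ_{ue}\xi,\,r_u^\dagger Q_eZ_{ue}\xi}.
\]
The cross terms thus total at most $4\sum_e\sum_{u\ne e}\|w_eQ_uZ_{ue}\xi\|^2\le4\sum_e\|w_eZ_e'\xi\|^2$. This proves~\eqref{eq:row}.

Now expand
\[
\Big[\sum_uD_u,U\Big]=\sum_u[D_u,X_u]Z_u-\sum_eX_e\sum_{u\ne e}[D_u,Q_u]Z_{ue}.
\]
The first sum is covered by~\eqref{eq:row}. In the range of the $e$th term of the second sum, $e$ and at most one other index are active. So each pattern of activity occurs in at most two terms, and it suffices to add up their squared norms. Apply~\eqref{eq:row} to the vector $Q_e\xi$ and the indices other than $e$. For each fixed $u$, the projections that multiply $w_u$ add up over $e$ to at most $2I$.
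\end{proof}

We also use a simple observation. Let $B=(\cN_v+\kappa)^{1/2}$, and let $U$ be a unitary with $\|[\cN_v,U]\xi\|\le\lambda\|B\xi\|$ for all $\xi$. Then $\|BU\xi\|^2=\|B\xi\|^2+\ip{U\xi,[\cN_v,U]\xi}$, and so
\begin{equation}\label{eq:grow}
\|BU\xi\|\le\|B\xi\|+\lambda\|\xi\|.
\end{equation}
In particular $\|BU\xi\|\le2\|B\xi\|$ when $\lambda\le\sqrt\kappa$.

\begin{lemma}\label{lem:climb}
There are $\Lambda=\Ot(1)$ and a constant $C_2$ with the following property. Let $v$ have height $h$, and put $B_v=(\cN_v+\Lambda^2K^h)^{1/2}$. Then
\begin{align*}
\|[\cN_v,U_v]\xi\|&\le C_2^h\,\Lambda K^{-h/2}\,\|B_v\xi\|&&\text{for all }\xi,\\
\|[\Gamma_v,U_v]\xi\|,\ \|[\Gamma_v^\dagger,U_v]\xi\|&\le C_2^h\,\Lambda K^{-h/2}\sqrt{K/m}\;\|B_v\xi\|&&\text{for }\xi\in\cH .
\end{align*}
\end{lemma}
\begin{proof}
Let $h=0$. The second bound is Lemma~\ref{lem:leaf}. For the first, apply Lemma~\ref{lem:squares} to the cells of the leaf, with $D_\alpha=A_\alpha^2$ and with the operators of Lemma~\ref{lem:cell}. The projection $Q_\alpha=I-\bra{\text{blank}}O_\alpha\ket{\text{blank}}$ satisfies the same bound as $O_\alpha$. There are $\lceil1/\eta\rceil$ cells. So the operator that reports the unique cell that is not out has commutator with $\cN_v$ bounded by $\Ot(1)\|(\cN_v+1)^{1/2}\xi\|$. We can implement $U_v$ with four controlled calls to this operator, at $y$ and at $y^\tau$, together with gates that do not touch the fields. By~\eqref{eq:grow}, the first bound holds for a suitable $\Lambda$. We also take $\Lambda$ large enough that the bound in Lemma~\ref{lem:table} is at most $\Lambda m^{-1/2}$.

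Assume the lemma for a non-root node $v$ of height $h$. Let $D$ be one of $\cN_v,\Gamma_v,\Gamma_v^\dagger$, and let $\lambda$ be the coefficient in its bound. Since $K\ge C_2$, \eqref{eq:grow} shows that $U_v$ at most doubles $\|B_v\xi\|$. The operators $\Rot_v$ and $\Read_v$ commute with $B_v$. From $R_v=I+U_v(\Rot_v-I)U_v$ we get
\[
[D,R_v]=[D,U_v](\Rot_v-I)U_v+U_v(\Rot_v-I)[D,U_v]+U_v[D,\Rot_v]U_v .
\]
On $\xi$, the first two terms have norm at most $C\lambda K^{-1/2}\|B_v\xi\|$. The last term vanishes if $D=\cN_v$. Otherwise Lemma~\ref{lem:table} bounds it by
\[
\Lambda m^{-1/2}\|\xi\|\le K^{-h/2}m^{-1/2}\|B_v\xi\|\le\lambda K^{-1/2}\|B_v\xi\| .
\]
The same estimates apply to $R_v^\dagger$ and to $[D,\Read_v]$. Hence
\[
\|[D,O_v]\xi\|\le C\lambda K^{-1/2}\|B_v\xi\|.
\]
Restricting to a blank output array gives the same bound for $Q_v$.

Finally, apply Lemma~\ref{lem:squares} to the $K$ children $u$ of a node $v'$, with $w_u=C\lambda K^{-1/2}B_u$. Since $\sum_uB_u^2=B_{v'}^2$, the lemma holds for $v'$.
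\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $0<\mu<1$. Let $\psi$ be the initial state of the algorithm and the hidden registers. By Lemma~\ref{lem:sim}, $P(\mu)=\ip{\psi,\mathcal U\psi}$, where $\mathcal U$ runs the algorithm, projects on acceptance, and runs it backward. The operator $\mathcal U$ does not depend on $\mu$ and is diagonal in the types.

Let $P_\alpha^0$ and $P_\alpha^1$ be the acceptance probabilities conditioned on $\alpha$ having zero and nonzero type. Then $P'(\mu)=\sum_\alpha(P_\alpha^1-P_\alpha^0)$. In $\psi$ there are no particles and no items, so $\iota_sk_sJ_s$ and its adjoint act on it as the identity. It follows that
\[
\ip{\psi,\mathcal U\Gamma_\alpha\psi}=\sqrt{\mu(1-\mu)}\,P_\alpha^1,\qquad
\ip{\psi,\Gamma_\alpha\mathcal U\psi}=\sqrt{\mu(1-\mu)}\,P_\alpha^0 .
\]
Therefore
\[
\sqrt{\mu(1-\mu)}\;P'(\mu)=\ip{\psi,[\mathcal U,\Gamma_{\rm root}]\psi}.
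\]

The operator $\mathcal U$ is a product of $4q$ copies of $U_{\rm root}$ and of contractions that commute with $\Gamma_{\rm root}$ and $B_{\rm root}$. Every intermediate vector $\psi'$ is admissible. By~\eqref{eq:grow}, Lemma~\ref{lem:climb} and $q\le K^L$,
\[
\|B_{\rm root}\psi'\|\le\Lambda K^{L/2}+4q\,C_2^L\Lambda K^{-L/2}\le5C_2^L\Lambda K^{L/2}.
\]
Expand the commutator into $4q$ terms and apply the second bound of Lemma~\ref{lem:climb} to each. This gives
\[
\sqrt{\mu(1-\mu)}\;|P'(\mu)|\le20\,q\,C_2^{2L}\Lambda^2\sqrt{K/m}.
\]
Integrate over $\mu$, using $\int_0^1d\mu/\sqrt{\mu(1-\mu)}=\pi$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:intro} and~\ref{thm:lip}]
Given a dimension $d_0$, take $K=2^{\lceil\sqrt{\log d_0}\rceil}$ and the largest $L$ with $d=K^{3L}\le d_0$. Then $L=O(\sqrt{\log d_0})$ and $\sqrt m=K^L\ge d_0^{1/3}/K$. By Theorem~\ref{thm:main}, any constant gap between $P(0)$ and $P(1)$ requires $d_0^{1/3}2^{-O(\sqrt{\log d_0})}$ queries. Adding dummy variables preserves the Lipschitz property, monotonicity and the relative size of a matching.

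By Lemma~\ref{lem:yesno}, $F$ is Lipschitz when $\mu=0$. When $\mu=1$, its expected distance from Lipschitz is at least some constant $c_1$, because one endpoint of each matched edge must change. So it is $(c_1/2)$-far with probability at least $c_1/2$. A $(c_1/2)$-tester, repeated $O(1)$ times to bring its error below $c_1/8$, produces a constant gap. This proves Theorem~\ref{thm:lip}.

For Theorem~\ref{thm:intro}, take $d_0=\lfloor\sqrt n\rfloor$ and apply Lemma~\ref{lem:red}. The function $f$ is monotone when $\mu=0$, and its expected distance from monotone is at least a constant when $\mu=1$. The same argument gives the bound $n^{1/6}2^{-O(\sqrt{\log n})}$.
\end{proof}

\end{document}
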